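\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\fkm}{\mathfrak{m}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\pk}{pk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[Maximal modifying modules of arbitrary rank]{Maximal modifying modules of arbitrary rank:\\ the case of toric singularities}
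\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consistent dimer models describe those non-commutative crepant resolutions (= NCCRs) of a three dimensional Gorenstein toric singularity which are given by sums of rank one modules. We classify all NCCRs, for every lattice polygon and with no restriction on ranks. Indecomposable modifying modules of rank $r$ correspond bijectively to integer valued functions on an $r$-fold cover of the cycle of vertices satisfying two explicit conditions. Whether two of them occur in a common NCCR is decided by counting local maxima. We also show that every modifying module is built from divisorial ideals by elementary modifications along the toric boundary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Backgrounds}
Let $R$ be a three dimensional complete local Gorenstein normal domain. A reflexive $R$-module $M$ is \emph{modifying} if $\End_R(M)$ is Cohen--Macaulay. If this ring also has finite global dimension, it is a \emph{non-commutative crepant resolution} (= NCCR) in the sense of Van den Bergh \cite{VdB}. Iyama and Wemyss proved that all NCCRs of $R$ are derived equivalent, and their mutation produces new NCCRs from a given one \cite{IW1}.

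A description of \emph{all} NCCRs is available for few singularities. It is known for compound Du Val singularities \cite{IW2,IW3}. Nordskova and Van den Bergh recently obtained one for anticanonical cones over smooth del Pezzo surfaces, in terms of geometric helices, and proved that these NCCRs are connected by mutations \cite{NVdB}; see also Bousseau \cite{Bou}.

\subsection{The case of toric singularities}
From now on $R$ is the toric singularity of a lattice polygon $\Delta$. The NCCRs given by sums of rank one modules are called \emph{splitting}, or toric. They exist and come from consistent dimer models \cite{Bro,Gul,IU,Boc1,Boc2}. For the sixteen reflexive polygons, Nakajima listed the splitting ones and showed that they are connected by mutations \cite{Nak}. Tomonaga classified them, in any dimension, when the class group has rank one \cite{Tom}.

However, a mutation of a splitting NCCR usually has a summand of higher rank, and dimer models do not describe the result. Among the polygons with an interior lattice point, the work cited above classifies all NCCRs only for the five polygons of smooth toric del Pezzo surfaces.

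\begin{question}\label{que}
What are all the NCCRs of $R$, and how are their summands related to rank one modules?
\end{question}

We answer this for every $\Delta$. Let $v_1,\dots,v_n\in\ZZ^2\times\{1\}$ be the vertices of $\Delta$ in counterclockwise order, with indices modulo $n$. Let $\sfM=\Hom(\ZZ^3,\ZZ)$, and let $w\in\sfM$ be the element with $\langle w,v_p\rangle=1$ for all $p$. The monomial $W=x^w$ cuts out the toric boundary.

A \emph{height function of rank $r$} is a map $h\colon\ZZ/rn\ZZ\to\RR$. It is \emph{integral} if its values are integers, and \emph{primitive} if $h(\cdot+jn)\ne h$ for $0<j<r$. Integral height functions $h,h'$ of the same rank are \emph{equivalent} if $h'(i)=h(i+jn)+\langle m,v_i\rangle$ for some $j\in\ZZ$ and $m\in\sfM$.

Let $h,h'$ have ranks $r,r'$. The pairs $(i,i')\in\ZZ/rn\ZZ\times\ZZ/r'n\ZZ$ with $i\equiv i'\pmod n$ fall into cycles under $(i,i')\mapsto(i+1,i'+1)$. For $m\in\sfM$ put
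\[
g_m(i,i')=h'(i')-h(i)-\langle m,v_i\rangle .
\]
A \emph{peak} is a proper interval of one of these cycles on which $g_m$ is constant and strictly larger than at the pairs just before and after it. The constant is the \emph{level} of the peak. We write $\pk_m(h,h')$ for the number of peaks. It depends only on $m$ modulo $w$.

For $1\le p\le n$, let $U_p(h)\subset\GL_r$ be the unipotent group of matrices $1+(a_{\beta\alpha})_{0\le\alpha,\beta<r}$ with $a_{\beta\alpha}=0$ unless $h(p+\beta n)<h(p+\alpha n)$. Let $C_r$ be the matrix sending $e_0\mapsto e_1\mapsto\dots\mapsto e_{r-1}\mapsto(-1)^{r-1}e_0$.

\begin{definition}
A primitive integral height function $h$ of rank $r$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $C_r\in U_1(h)U_2(h)\cdots U_n(h)$, and
\item[(A2)] $\pk_0(h,h)=r^2-1$, and $\pk_m(h,h)=r^2$ for all $m\notin\ZZ w$.
\end{itemize}
Two inequivalent admissible functions $h,h'$ of ranks $r,r'$ are \emph{compatible} if $\pk_m(h,h')=rr'$ for all $m\in\sfM$.
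\end{definition}

Only finitely many $m$ modulo $w$ need to be tested in these conditions (Lemma~\ref{linear}).

\begin{theorem}[see Section~\ref{sec_class}]\label{main1}
Let $R$ be any three dimensional complete local Gorenstein toric singularity.
\begin{enumerate}
\item There is a bijection $h\mapsto Y_h$ from equivalence classes of admissible height functions of rank $r$ to isomorphism classes of indecomposable modifying $R$-modules of rank $r$.
\item For inequivalent $h$ and $h'$, the module $Y_h\oplus Y_{h'}$ is modifying if and only if $h$ and $h'$ are compatible.
\item Basic modules giving NCCRs of $R$ correspond bijectively to maximal sets of pairwise compatible classes. Each such set has $2\,\mathrm{Area}(\Delta)$ elements. Two NCCRs are related by a non-trivial mutation at an indecomposable summand if and only if their sets differ in exactly one element.
\end{enumerate}
\end{theorem}

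The sets consisting of rank one functions give the splitting NCCRs. So Theorem~\ref{main1} extends the description by dimer models to all NCCRs. It also gives a basis of each NCCR (Corollary~\ref{basis}).

Our second result answers the other half of Question~\ref{que}. We call a reflexive submodule $Y'$ of a modifying module $Y$ an \emph{elementary modification} of $Y$ if $WY\subset Y'$ and $Y\oplus Y'$ is modifying. The relation is symmetric up to isomorphism, since $WY$ is then an elementary modification of $Y'$.

\begin{theorem}[see Section~\ref{sec_mod}]\label{main2}
Every indecomposable modifying $R$-module of rank at least two becomes decomposable after finitely many elementary modifications. Hence every modifying module is obtained from divisorial ideals by repeatedly taking direct sums and elementary modifications, with all intermediate modules modifying.
\end{theorem}

We do not prove that all NCCRs of $R$ are connected by mutations. Theorem~\ref{main1} turns this into a problem about height functions, which we leave open in Question~\ref{last}.

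Several ideas come from elsewhere. Restricting a rigid sheaf to an anticanonical divisor and modifying it along a curve is the method of Kuleshov and Orlov \cite{KO}. The normal form in Section~\ref{sec_height} rests on the matrix problem used for bundles on cycles of projective lines \cite{DG}. In rank one, counting peaks is the familiar Cohen--Macaulay test for divisorial ideals (see \cite{Boc1}), an analogue of weak separation in \cite{JKS}. Theorem~\ref{main2} is in the spirit of Katz's rank reduction for rigid local systems \cite{Katz}. Its proof uses a heat flow and Sturm's principle, as in Angenent's work on intersections of moving curves \cite{Ang}.

\subsection*{Conventions and Notations}
The ground field $K$ is algebraically closed of characteristic zero. We write $S=K[x^m\mid m\in\sfM,\ \langle m,v_p\rangle\ge0\text{ for all }p]$, and $(R,\fkm)$ for its completion at the torus fixed point. Modules are finitely generated, and ``graded'' means $\sfM$-graded. Maps are composed from right to left.

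\section{Preliminaries}

\subsection{Maximal modifying modules}
A modifying module $M$ is \emph{maximal modifying} (= MM) if every reflexive $X$ with $M\oplus X$ modifying lies in $\operatorname{add}M$. We use the following known facts.

\begin{proposition}\label{known}
\begin{enumerate}
\item $R$ has an NCCR given by a sum of $2\,\mathrm{Area}(\Delta)$ pairwise non-isomorphic completed graded modules of rank one \cite{Bro,Gul,IU}.
\item A module gives an NCCR if and only if it is MM. All NCCRs are derived equivalent, so all basic MM modules have the same number of summands. Every modifying module is a summand of an MM module \cite[4.16, 4.18, 5.11]{IW1}.
\item Mutation at an indecomposable summand changes at most that summand of a basic MM module. Two basic MM modules differing in exactly one summand are mutations of each other (\cite[\S5]{IR}, \cite[\S6]{IW1}; see \cite[\S2.2]{Nak}).
\end{enumerate}
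\end{proposition}

\subsection{Preliminaries of toric singularities}
A \emph{filtered space} is a finite dimensional $K$-vector space $V$ with, for each $p\in\ZZ/n\ZZ$, an increasing right continuous filtration $(V^p(a))_{a\in\RR}$ running from $0$ to $V$. The \emph{height} of $x\ne0$ in the $p$-th filtration is $\hgt_p(x)=\min\{a\mid x\in V^p(a)\}$. We call $V$ \emph{integral} if all heights are integers. A basis is \emph{adapted} to a filtration if each step is spanned by part of it. Any two filtrations have a common adapted basis.

By Klyachko's description \cite{Kly,Per}, the rule
\[
V\longmapsto Y(V)=\bigoplus_{m\in\sfM}\Bigl(\bigcap_pV^p(\langle m,v_p\rangle)\Bigr)x^m
\]
is an equivalence from integral filtered spaces to graded reflexive $S$-modules.

Let $V,V'$ be filtered spaces, not necessarily integral. For $m\in\sfM$ and $t\in\RR$ put
\[
F^p_m(t)=\{f\in\Hom_K(V,V')\mid fV^p(a)\subset V'^p(a+\langle m,v_p\rangle+t)\text{ for all }a\}.
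\]
Consider the following complex $C_m(t)$ in degrees $0,1,2$:
\[
\bigoplus_p\bigl(F^p_m(t)\cap F_m^{p+1}(t)\bigr)\longrightarrow\bigoplus_pF^p_m(t)\longrightarrow\Hom_K(V,V').
\]
The first map is $(f_p)\mapsto(f_p-f_{p-1})$ and the second is the sum. We write $H_m(t)=\bigcap_pF^p_m(t)$ for its zeroth cohomology and $E_m(t)$ for its first. Note that $E_m(t)=0$ for $|t|\gg0$ and that $C_{m+w}(t)=C_m(t+1)$. We say that $(V,V')$ is \emph{orthogonal} if $E_m(t)=0$ for all $m$ and $t$.

Suppose that $V,V'$ are integral, and let $X=\Hom_S(Y(V),Y(V'))$. Then $X_m=H_m(0)$. The complex of face localizations \cite[6.2.5]{BH} identifies the degree $m$ part of the second local cohomology of $X$ with $E_m(0)$. As $X$ is reflexive, its completion is Cohen--Macaulay if and only if $(V,V')$ is orthogonal. We call $V$ \emph{modifying} if $(V,V)$ is orthogonal.

The next lemma is the usual interleaving argument of persistence theory.

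\begin{lemma}\label{closed}
Suppose that for every $\varepsilon>0$ the filtrations of $V$ and $V'$ can be changed, moving the height of each vector by at most $\varepsilon$, so that the pair becomes orthogonal. Then $(V,V')$ is orthogonal.
\end{lemma}

\begin{proof}
The inclusion $C_m(t)\subset C_m(t+4\varepsilon)$ factors through the complex of the changed pair at $t+2\varepsilon$. So it induces zero on $E_m(t)$. For small $\varepsilon$ this inclusion is an equality.
\end{proof}

\subsection{Gradings on modifying modules}
The following is a variant of the gradability of rigid modules in \cite{KMV}. It includes non-isolated singularities.

\begin{proposition}\label{graded}
The map $V\mapsto\widehat{Y(V)}$ is a bijection from isomorphism classes of indecomposable integral modifying filtered spaces, up to shifting all heights by $(\langle m,v_p\rangle)_p$ with $m\in\sfM$, to isomorphism classes of indecomposable modifying $R$-modules.
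\end{proposition}

\begin{proof}
Choose an injective homomorphism $\xi\colon\sfM\to K$, and let $\partial$ be the continuous derivation of $R$ with $\partial x^m=\xi(m)x^m$. A \emph{connection} on a module $Y$ is a $K$-linear map $\nabla$ with $\nabla(fy)=\partial(f)y+f\nabla y$. Completed graded modules have connections, and a connection on a module induces one on each summand.

Let $Y$ be modifying, and let $N$ be the module of Proposition~\ref{known}(1). At a non-maximal prime, the reflexive module $\Hom_R(N,Y)$ is Cohen--Macaulay, hence projective over $\End_R(N)$. So $Y$ lies in $\operatorname{add}N$ locally on the punctured spectrum $U$, and it has local connections there. The obstruction to gluing them lies in $H^1(U,\End_R(Y))=H^2_\fkm(\End_R(Y))=0$. Thus $Y=\Gamma(U,Y)$ has a connection $\nabla$.

Decompose each $Y/\fkm^jY$ into generalized eigenspaces of $\nabla$. The decompositions are compatible as $j$ varies, and $x^m$ shifts eigenvalues by $\xi(m)$. Lift a homogeneous basis of $Y/\fkm Y$ to homogeneous elements of $Y$. They generate an $S$-module which is graded by eigenvalues and has completion $Y$. Choosing representatives of the cosets of $\xi(\sfM)$ makes this an $\sfM$-grading. The graded module is reflexive because its completion is.

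If a graded module is indecomposable, its non-invertible homogeneous endomorphisms span an ideal of codimension one, which is the graded radical. So its completion has a local endomorphism ring. For the same reason, an isomorphism between two such completions has an invertible homogeneous component.
\end{proof}

\section{Height functions arising from filtered spaces}\label{sec_height}

\subsection{Frames}
A \emph{band} in a filtered space $V$ consists of a height function $h$ of some rank $r$, a matrix $J\in\GL_d$, and rows $b_i$ ($i\in\ZZ$) of $d$ vectors of $V$ with $b_{i+rn}=b_iJ$. A \emph{frame} of $V$ is a finite set of bands with the following properties.
\begin{itemize}
\item[(F1)] For each $p$, the entries of the rows $b_{p+\alpha n}$ ($0\le\alpha<r$) of all bands form a basis adapted to the filtrations $p$ and $p+1$. The entries of $b_i$ have height $h(i)$ in the filtration $i$, and height $h(i+1)$ in the filtration $i+1$.
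\item[(F2)] The entries of $b_i-b_{i-1}$ have height less than $h(i)$ in the filtration $i$.
\end{itemize}
If $V$ has a frame with a single band and $d=1$, we say that $V$ has \emph{shape} $h$.

\begin{proposition}\label{frame}
Every filtered space has a frame in which each $h$ is primitive and each $J$ is a Jordan block. The pairs $(h,J)$ are unique up to their order and up to replacing $h$ by $h(\cdot+jn)$.
\end{proposition}

\begin{proof}
For each $p$ choose a basis adapted to the filtrations $p$ and $p+1$. The $(p-1)$-th and $p$-th bases induce two bases of $\gr^p_aV$, related by an invertible matrix $A_{p,a}$. Its rows are divided into stripes by $\hgt_{p-1}$, and its columns by $\hgt_{p+1}$.

A change of the $p$-th basis is composed of the following moves.
\begin{itemize}
\item A change among the vectors of heights $(a,b)$. It acts simultaneously on the column stripe $b$ of $A_{p,a}$ and on the row stripe $a$ of $A_{p+1,b}$.
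\item Adding vectors of heights $(a,b')$ with $b'<b$ to vectors of heights $(a,b)$. This acts only on the columns of $A_{p,a}$.
\item Adding vectors of heights $(a',b)$ with $a'<a$ to them. This acts only on the rows of $A_{p+1,b}$.
\item Adding vectors with both heights smaller. This has no effect.
\end{itemize}
This matrix problem is a bunch of chains in which every stripe is tied to exactly one other stripe. By the classification of Nazarova--Roiter and Bondarenko \cite{NR,Bon} (see also \cite{DG}), each representation is uniquely a direct sum of strings and bands. A band is given by a non-periodic cyclic word and an invertible Jordan block; its normal form has identity blocks along the word except for that one block. Strings have a zero row or column, so they do not occur. Here a cyclic word is a periodic sequence of heights, and the normal form of the bands is (F2).
\end{proof}

The union of frames of $V$ and $V'$ is a frame of $V\oplus V'$. So a filtered space with a primitive shape is indecomposable.

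\begin{lemma}\label{exist}
A height function $h$ of rank $r$ is the shape of some filtered space if and only if it satisfies {\rm(A1)}. In that case $J=(-1)^{r-1}$.
\end{lemma}

\begin{proof}
Given such a frame, put $B_p=(b_p,b_{p+n},\dots,b_{p+(r-1)n})$. Condition (F2) says that $B_p=B_{p-1}u_p$ with $u_p\in U_p(h)$. Periodicity says that $u_1\cdots u_n$ sends $e_0\mapsto\dots\mapsto e_{r-1}\mapsto Je_0$. Its determinant is $1$, so $J=(-1)^{r-1}$.

Conversely, let $C_r=u_1\cdots u_n$. Take a basis $B_0$ of $K^r$, put $B_p=B_{p-1}u_p$, and define the $p$-th filtration by giving the $\alpha$-th vector of $B_{p-1}$ the height $h(p+\alpha n)$. Then (F1) and (F2) hold.
\end{proof}

\subsection{Counting peaks}
Write $t^-$ for a number slightly smaller than $t$. Let $G_m(t)$ be the zeroth cohomology of $C_m(t)/C_m(t^-)$. An element of $G_m(t)$ is determined by its \emph{symbols}, the induced maps $\gr^pV\to\gr^pV'$ of degree $\langle m,v_p\rangle+t$. We have an exact sequence
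\[
0\to H_m(t^-)\to H_m(t)\to G_m(t)\to E_m(t^-)\to E_m(t).
\]

\begin{proposition}\label{count}
Let $V,V'$ be filtered spaces, and let $m\in\sfM$.
\begin{enumerate}
\item We have $\sum_t\dim G_m(t)\ge\dim V\dim V'$, with equality if and only if $E_m(t)=0$ for all $t$. In that case $H_m(t)\to G_m(t)$ is surjective for all $t$.
\item Suppose that $V$ and $V'$ have frames with a single band, with data $(h,J)$ and $(h',J')$ of sizes $d$ and $d'$. Then
\[
\sum_t\dim G_m(t)=dd'\pk_m(h,h')+z .
\]
Here $z$ is a sum over the cycles on which $g_m$ is constant. Such a cycle contributes the dimension of the space of $d'\times d$ matrices intertwining the powers of $J$ and $J'$ by which the frames change along it.
\end{enumerate}
If $d=d'=1$, a peak $P$ of level $t$ gives a basis element of $G_m(t)$. Its symbols are the sums of the matrix units $b_i\mapsto b'_{i'}$ with $(i,i')\in P$.
\end{proposition}

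\begin{proof}
(1) The space $H_m(t)$ increases from $0$ to $\Hom_K(V,V')$. Hence the sum exceeds $\dim V\dim V'$ by the total dimension of the kernels of the maps $E_m(t^-)\to E_m(t)$. Since $E_m(t)=0$ for $t\gg0$, these kernels all vanish only if every $E_m(t)$ does.

(2) First let $d=d'=1$. By (F1), the matrix units $b_i\mapsto b'_{i'}$ with $i\equiv i'\equiv p$ form a basis of $\Hom_K(V,V')$ adapted to $F_m^p$ and $F_m^{p+1}$. The unit indexed by $(i,i')$ enters these filtrations at $g_m(i,i')$ and $g_m(i+1,i'+1)$ respectively. By (F2), the units indexed by $(i,i')$ and $(i-1,i'-1)$ have the same symbol in the $p$-th filtration.

So $C_m(t)/C_m(t^-)$ splits according to the cycles. View a cycle as a graph whose vertices are the pairs. The degree one term has a basis indexed by the vertices where $g_m=t$. The degree zero term has a basis indexed by the edges on which the maximum of $g_m$ is $t$. The differential is the signed incidence map.

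A maximal proper interval on which $g_m=t$ contributes one dimension to the kernel if both edges leaving it are present, and nothing otherwise. Both are present exactly when the interval is a peak. A cycle on which $g_m$ is constantly $t$ contributes the invariants of the monodromy along it. For general $d,d'$, replace scalars by $d'\times d$ matrices.
\end{proof}

\subsection{Sign changes}
For a cyclic real sequence $x$, let $s^-(x)$ be the number of its sign changes after zeros are deleted. Let $s^+(x)$ be the largest number of sign changes obtained by giving signs to the zeros. Both numbers are even. The function $s^-$ is lower semicontinuous and $s^+$ is upper semicontinuous. A cyclic function whose sequence of differences is $x$ has $s^-(x)/2$ peaks.

Put $a_i=v_{i+1}-v_i\in\ZZ^2$. Let $\calY$ be the plane of sequences $(\ell(a_i))_i$, where $\ell$ is a real linear form. The sequences $y_m=(\langle m,a_i\rangle)_i$ form a lattice in $\calY$ isomorphic to $\sfM/\ZZ w$.

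\begin{lemma}\label{linear}
Regard elements of $\calY$ as sequences on $\ZZ/rn\ZZ$. Then $s^\pm(y)=2r$ for $0\ne y\in\calY$. Moreover, for $x$ in any bounded set, $s^\pm(x-y_m)=2r$ for all $m$ outside a fixed finite subset of $\sfM/\ZZ w$.
\end{lemma}

\begin{proof}
The vectors $a_i$ turn once around the origin, and $\det(a_i,a_{i+1})>0$. So a non-zero linear form changes sign twice on them, and any zero lies between two opposite signs. The condition $s^+=s^-=2r$ is open and invariant under scaling. The second claim follows because the unit circle of $\calY$ is compact.
\end{proof}

\section{Classification of maximal modifying modules}\label{sec_class}

\begin{proof}[Proof of Theorem~\ref{main1}]
We first locate the cycles on which $g_m$ is constant. If $h,h'$ are primitive and integral, such a cycle exists only if they are equivalent. Let $h=h'$ and suppose that $h(i+jn)-h(i)-\langle m,v_i\rangle=t$ for all $i$. Summing over the $r$ shifts of $i$ by multiples of $n$ gives $\langle m,v_i\rangle=-t$. So $m\in\ZZ w$, and primitivity forces the cycle to be the diagonal.

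(1) By Proposition~\ref{graded} it suffices to work with filtered spaces. Let $V$ be integral, indecomposable and modifying, and take a frame as in Proposition~\ref{frame}. The projection onto any one band defines an idempotent of the algebra $G_0(0)$. By Proposition~\ref{count}(1), this algebra is a quotient of the local algebra $H_0(0)$ of endomorphisms of $V$. So there is only one band, with data $(h,J)$ say.

The centralizer of the Jordan block $J$ has dimension $d$. Proposition~\ref{count} therefore gives
\[
(dr)^2=d^2\pk_0(h,h)+d .
\]
Hence $d=1$ and $\pk_0(h,h)=r^2-1$. For $m\notin\ZZ w$ the same proposition gives $\pk_m(h,h)=r^2$. Together with Lemma~\ref{exist}, this shows that $V$ has an admissible shape $h$. It is unique up to $h\mapsto h(\cdot+jn)$, and shifting the grading of $Y(V)$ adds a function $\langle m,v_i\rangle$ to it.

Conversely, let $h$ be admissible. By Lemma~\ref{exist} there is a filtered space $V$ of shape $h$. It is indecomposable because $h$ is primitive. Let $V'$ be any filtered space of the same shape. Both frames have $J=(-1)^{r-1}$, so the diagonal cycle contributes $1$ when $m\in\ZZ w$. By (A2) and Proposition~\ref{count}, the pair $(V,V')$ is orthogonal.

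Taking $V'=V$ shows that $V$ is modifying. In general, the element of $G_0(0)$ given by the diagonal lifts to a filtered map $V\to V'$. This map is bijective on every $\gr^p$, so it is an isomorphism. Thus $Y_h:=\widehat{Y(V)}$ is well defined, and $h\mapsto Y_h$ is a bijection.

(2) No cycle is constant. So $\Hom_R(Y_h,Y_{h'})$ is Cohen--Macaulay if and only if $\pk_m(h,h')=rr'$ for all $m$. A cyclic function has as many peaks as its negative, so $\pk_m(h,h')=\pk_{-m}(h',h)$. The condition for $\Hom_R(Y_{h'},Y_h)$ is therefore the same.

(3) This follows from (1), (2) and Proposition~\ref{known}.
\end{proof}

\begin{corollary}\label{basis}
Let $h_1,\dots,h_N$ be pairwise compatible admissible functions, with filtered spaces $V_1,\dots,V_N$. Then $\End_S(\bigoplus_kY(V_k))$ is a free $K[W]$-module. It has a homogeneous basis consisting of the $N$ identity maps and one map $Y(V_k)\to Y(V_l)$ of degree $m$ for each $m\in\sfM$ and each peak of level $0$ of $(h_k,h_l)$ with respect to $m$. Modulo $W$, these maps compose as their symbols do.
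\end{corollary}

\begin{proof}
Multiplication by $W$ is the inclusion $H_m(-1)\subset H_m(0)$. By orthogonality its cokernel is $G_m(0)$, whose basis is described in Proposition~\ref{count}.
\end{proof}

\begin{example}
In rank one, $h$ is a torus invariant divisor, and (A1) and (A2) always hold. Two classes are compatible exactly when $h'-h-\langle m,v_\bullet\rangle$ has one peak for every $m$.

In rank two, put $g(i)=h(i+n)-h(i)$. The group $U_p(h)$ is upper triangular, lower triangular or trivial according to the sign of $g(p)$. Three alternating triangular factors are needed to produce $C_2$, and they suffice. Since $g(i+n)=-g(i)$, condition (A1) says that $g$ changes sign at least six times on $\ZZ/2n\ZZ$. So $h$ is admissible if and only if $g$ has exactly three peaks, all of positive level, and $g-\langle m,v_\bullet\rangle$ has exactly two peaks for every $m\notin\ZZ w$.
\end{example}

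\begin{example}
Let $\Delta$ be a triangle, so that $R$ is an abelian quotient singularity, and take $h=(0,1,0,1,0,1)$. The differences of $g$ are $\pm2$ alternately. After subtracting $y_m$ they still alternate in sign if and only if $|\langle m,a_i\rangle|\le1$ for all $i$. Otherwise there are at most two peaks, and Proposition~\ref{count} shows that there are exactly two. Hence $h$ is admissible if and only if $\Delta$ has lattice width at least two.
\end{example}

\section{Elementary modifications of modifying modules}\label{sec_mod}

We fix an admissible height function of rank $r\ge2$, and denote its sequence of differences by $c^0$. In this section sequences are indexed by $\ZZ/rn\ZZ$. A \emph{column} is a residue class modulo $n$, and a \emph{word} is an integer sequence with sum zero. A word determines a height function up to a constant. For $0<j<r$ and $m\in\sfM$ put
\[
D_{j,m}x=x(\cdot+jn)-x-y_m,\qquad\sigma_{j,m}=s^-(D_{j,m}c^0).
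\]
Each $D_{j,m}c^0$ is non-zero with sum zero, so $\sigma_{j,m}\ge2$. Condition (A2) reads
\begin{equation}\label{total}
\frac12\sum_{0<j<r}\sigma_{j,m}=\begin{cases}r^2-r&(m\notin\ZZ w),\\ r^2-1&(m\in\ZZ w).\end{cases}
\end{equation}
We first deform $c^0$ without creating sign changes, and then lift the deformation to modules.

\subsection{Deformations of words}
Let
\[
\calK=\{u\in\RR^{rn}\mid s^+(D_{j,m}u)\le\sigma_{j,m}\text{ for all }j,m\}.
\]
This set is open by Lemma~\ref{linear}, and it is stable under adding $n$-periodic sequences.

Put $\alpha_i=1/\det(a_{i-1},a_i)>0$. The vector $\alpha_ia_{i-1}+\alpha_{i+1}a_{i+1}$ is parallel to $a_i$; write it as $\gamma_ia_i$. Define a symmetric operator $L$ on $\RR^{rn}$ by
\[
(Lu)(i)=\alpha_iu(i-1)-\gamma_iu(i)+\alpha_{i+1}u(i+1).
\]
It commutes with the shift by $n$. Its kernel contains $\calY$, and equals $\calY$ because a solution of $Lu=0$ is determined by two consecutive values. Since $L$ is cyclic tridiagonal with positive off-diagonal entries, it has the cyclic variation diminishing property \cite{MPS,BSZM}:
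\begin{equation}\label{sturm}
s^+(e^{tL}x)\le s^-(x)\qquad(x\ne0,\ t>0).
\end{equation}

Write $c^0=\bar c+c^1$, where $\bar c$ is $n$-periodic and $c^1$ has sum zero in each column. Put $u_t=e^{tL}c^1$. Then $D_{j,m}u_t=e^{tL}D_{j,m}c^0$, so $u_t\in\calK$ for all $t>0$. Let $\calK_0$ be the connected component of $\calK$ containing these points. Let $\calW$ be the set of words $\lfloor u\rfloor$, where $u\in\calK_0$ has no integer entry. It contains $c^0$, which equals $\lfloor u_t+\bar c+\frac12\rfloor$ for small $t$.

We say that a word $c'$ is obtained from a word $c$ by a \emph{step} if there is $u\in\calK$ with exactly two integer entries $u(a),u(b)$, lying in different columns, such that
\[
c(a)=u(a)-1,\quad c'(a)=u(a),\quad c(b)=u(b),\quad c'(b)=u(b)-1,
\]
and $c=c'=\lfloor u\rfloor$ at all other places.

\begin{lemma}\label{steps}
Any two words in $\calW$ are joined by a sequence of steps.
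\end{lemma}

\begin{proof}
Call $u$ \emph{generic} if no two entries in the same column differ by an integer. Every word in $\calW$ comes from a generic $u$. Fix a generic $u\in\calK_0$, and let $s$ vary over the $n$-periodic sequences. Increasing $s$ in one column raises the entries of $\lfloor u+s\rfloor$ one at a time. So these roundings are parametrized by their column sums in $\ZZ^n$. The words among them are joined by steps, each of which raises one column sum and lowers another.

Two generic points of $\calK_0$ are joined by a path in $\calK_0$ which crosses finitely many hyperplanes $u(i)-u(i+jn)\in\ZZ$, one at a time. At a crossing point $u$, all columns but one are generic. So we can choose $s$ such that $u+s$ has no integer entry and $\lfloor u+s\rfloor$ has sum zero. This word occurs on both sides of the hyperplane.
\end{proof}

\begin{lemma}\label{end}
Some word in $\calW$ is not the sequence of differences of an admissible height function of rank $r$.
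\end{lemma}

\begin{proof}
The vector $c^1$ is orthogonal to $\ker L$. So either $u_t\to0$, or $e^{-\mu t}u_t\to\varphi$ for an eigenvector $\varphi$ with eigenvalue $\mu>0$. In the first case $\calW$ contains the zero word $\lfloor u_t+\frac12\rfloor$, whose height function is not primitive.

In the second case we claim that $s^+(\varphi)<2r$. By \eqref{sturm} we have $s^+(\varphi)=s^-(\varphi)$. Choose $y\in\calY$ such that $\psi=\varphi+y$ vanishes at two consecutive places. Then $y\ne0$, because an eigenvector cannot vanish at two consecutive places. Also $\psi\ne0$ and $s^+(\psi)\ge s^-(\psi)+2$. Now $e^{tL}\psi=e^{\mu t}\varphi+y$. Letting $t\to-\infty$ and $t\to+\infty$, and using \eqref{sturm} and semicontinuity, we get
\[
2r=s^+(y)\ge s^+(\psi)\ge s^-(\psi)+2\ge s^-(\varphi)+2 .
\]
This proves the claim.

Perturb $u_t$ to a generic point. As $u_t$ has sum zero, adding a bounded number in one column and rounding gives a word $c^t\in\calW$, with $c^t-u_t$ bounded independently of $t$. For large $t$ we have $c^t\ne0$ and $s^-(c^t)\le s^+(\varphi)<2r$. So the corresponding height function $h$ is not constant and has fewer than $r$ peaks. If $h$ were the shape of a filtered space $V'$, this would contradict Proposition~\ref{count} for $m=0$ and the one dimensional space $V$ of shape $0$.
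\end{proof}

\subsection{Lifting a step to modules}

\begin{proposition}\label{lift}
Let $V$ be an integral filtered space of shape $h$, with differences $c$, and let $c'$ be obtained from $c$ by a step. Then there is an integral filtered space $V_1$ such that $\widehat{Y(V_1)}$ is an elementary modification of $\widehat{Y(V)}$. If $V_1$ is indecomposable, its shape has differences $c'$.
\end{proposition}

\begin{proof}
Let $u,a,b$ be as in the definition of a step. Let $A$ be the arc $\{a+1,\dots,b\}$ of $\ZZ/rn\ZZ$; it is non-empty and proper. For $0\le s\le1$ put $h_s=h+s\mathbf 1_A$. Its sequence of differences is $c_s=(1-s)c+sc'$.

Take a frame $(b_i)$ of $V$. Define $V_s$ to be the same vector space, with $p$-th filtration given by the basis $b_i$ ($i\equiv p$) and the heights $h_s(i)$. By (F2), $b_i-b_{i-1}$ is a combination of vectors $b_k$ with $k\equiv i$ and $h(k)\le h(i)-1$. Hence $(b_i)$ is still a frame of $V_s$ for $s<1$, and $V_s$ has shape $h_s$. The space $V_1$ is integral, and $WY(V)\subset Y(V_1)\subset Y(V)$.

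\smallskip
\emph{Orthogonality.} We first show that $(V_s,V_{s'})$ is orthogonal for $s,s'\in[0,1)$. On the cycle of pairs $(i,i+jn)$, the sequence of differences of $g_m$ is
\[
x=c_{s'}(\cdot+jn)-c_s-y_m .
\]

Let $j\ne0$. We claim that $x(i)$ and $(D_{j,m}u)(i)$ never have strictly opposite signs. Put $i'=i+jn$ and $y=y_m(i)\in\ZZ$, and suppose that $u(i')-y<u(i)$. At most one of $u(i),u(i')$ is an integer, so there are three cases.
\begin{itemize}
\item If neither is an integer, then $x(i)\le0$ because rounding down is monotone.
\item If $u(i')$ is an integer, then $c_{s'}(i')-y\le u(i')-y\le\lfloor u(i)\rfloor=c_s(i)$.
\item If $u(i)$ is an integer, then $c_{s'}(i')-y=\lfloor u(i')\rfloor-y\le u(i)-1\le c_s(i)$.
\end{itemize}
The opposite inequality is symmetric, so the claim holds. Thus $s^-(x)\le s^+(D_{j,m}u)\le\sigma_{j,m}$. This cycle therefore contributes at most $\sigma_{j,m}/2$ to the sum in Proposition~\ref{count}(2). This also holds if $x=0$, since a constant cycle contributes at most one.

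Let $j=0$. Then $x$ is $-y_m$ changed by less than one at the places $a$ and $b$. If $y_m\ne0$, only zero entries can change sign, and the contribution is at most $s^+(y_m)/2=r$. If $y_m=0$, the contribution is one.

By \eqref{total} the sum is at most $r^2$. So $(V_s,V_{s'})$ is orthogonal, by Proposition~\ref{count}(1). By Lemma~\ref{closed}, the same holds for all $s,s'\in[0,1]$. In particular $V\oplus V_1$ is modifying.

\smallskip
\emph{The shape of $V_1$.} Suppose that $V_1$ is indecomposable. By Section~\ref{sec_class} it has an admissible shape $h''$, with frame $(b''_i)$ say. We compare $V_1$ with $V_*=V_{2/3}$, whose shape is $h_*=h_{2/3}$. We take $m=0$, and say that maps in $H_0(t)$ have \emph{degree at most $t$}.

The function $h_*$ takes both integral and non-integral values, so no cycle for the pair $(h'',h_*)$ is constant. By Proposition~\ref{count} we can choose a lift of each peak, in both directions between $V_1$ and $V_*$. A map of degree at most $t$ is then a linear combination of the lifts of peaks of level at most $t$.

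The identity of the underlying space has degree at most $0$ as a map $V_1\to V_*$, and at most $1/3$ as a map $V_*\to V_1$. Expand both in lifts of peaks. A composite $V_1\to V_*\to V_1$ of two terms has degree at most $1/3$, hence at most $0$ because $V_1$ is integral. The endomorphism algebra of $V_1$ is local, so one of these composites is an automorphism. We obtain a bijective lift $\phi\colon V_1\to V_*$ of a peak, such that $\phi$ has degree at most $0$ and $\phi^{-1}$ has degree at most $1/3$. It follows that
\[
\hgt_p(x)=\lceil\hgt_p(\phi x)\rceil\qquad(0\ne x\in V_1,\ p\in\ZZ/n\ZZ).
\]
So the degree $0$ symbols of $\phi$ map onto the span of the $b_i$ with $i\notin A$. The degree $1/3$ symbols of $\phi^{-1}$ are injective on the span of the $b_i$ with $i\in A$.

In particular the peak of $\phi$ has level $0$. Along it $h_*(i)$ is an integer, so $i$ stays in the arc $A^c$. By surjectivity, $i$ runs through the whole of $A^c$. The other index runs through an arc $I$ of the same length, and $h''$ on $I$ agrees with $h_1$ on $A^c$. The kernels of the symbols of $\phi$ are spanned by the $b''_i$ with $i\notin I$.

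Now expand $\phi^{-1}$ in lifts of peaks. Since $\phi\phi^{-1}$ has degree $0$, the degree $1/3$ symbols of $\phi^{-1}$ land in those kernels. Distinct peaks involve distinct matrix units. So every peak of level $1/3$ occurring in the expansion has its $h''$-indices in $I^c$.

By locality again, the expansion has a term $\psi$ such that $\psi\phi$ is an automorphism of $V_1$. Then the degree $1/3$ symbols of $\psi$ are also injective on the span of the $b_i$ with $i\in A$. So the peak of $\psi$ has level $1/3$. Its $h_*$-index stays in $A$, where $h_*$ is not an integer, and runs through the whole of $A$. Its $h''$-index therefore runs through $I^c$, which has the same length. So $h''$ on $I^c$ agrees with $h_*+1/3=h_1$ on $A$. Altogether $h''$ is a shift of $h_1$, whose sequence of differences is $c'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $Y=Y_h$ have rank $r\ge2$, and let $c^0$ be the sequence of differences of $h$. By Lemmas~\ref{steps} and \ref{end}, a finite sequence of steps leads from $c^0$ to a word which does not come from an admissible function. Apply Proposition~\ref{lift} along this sequence. As long as the module stays indecomposable, its shape is admissible and has the current word as its sequence of differences. So the module becomes decomposable, at the latest after the last step. Its summands are modifying and have smaller rank, and the second assertion follows by induction on the rank.
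\end{proof}

By Theorem~\ref{main1}, the connectedness of the exchange graph of all MM modules is equivalent to a positive answer to the following question.

\begin{question}\label{last}
For an arbitrary lattice polygon, can any two maximal sets of compatible admissible height functions be joined by exchanging one element at a time?
\end{question}

\end{document}
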